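# The Monge–Mather shortening principle under lower Ricci bounds, and the structure of non-Hilbertian CD spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the distance between two geodesics of an optimal transport changes by at most a bounded factor at interior times, with constants that require only a lower Ricci bound and a dimension bound. The estimate holds in every space that is locally CD(K,N) and whose Cheeger energy satisfies the parallelogram law up to an arbitrary multiplicative constant. We deduce that these spaces are non-branching and rectifiable, have constant dimension, and have a unique normed tangent almost everywhere. We also prove a bi-Lipschitz splitting theorem. The results apply to locally RCD spaces and to Gromov–Hausdorff limits of uniformly elliptic Finsler manifolds. The proofs use neither the heat flow nor the Bochner inequality.

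## 1. Introduction

### 1.1 Previous results

Limits of Riemannian manifolds with Ricci curvature bounded below are rectifiable (Cheeger–Colding [CC]) and have constant dimension (Colding–Naber [CN]). For RCD(K,N) spaces, that is, CD(K,N) spaces with quadratic Cheeger energy, one has the splitting theorem (Gigli [G2]), rectifiability (Mondino–Naber [MN]), constancy of the dimension (Bruè–Semola [BS]) and non-branching (Deng [D]). This theory rests on a globally defined linear heat flow. Much less is known without it.

*Local curvature bounds.* Ambrosio, Nobili, Renzi and Vitillaro [ANRV] prove that the local condition $\mathsf{RCD}_{loc}(K(\cdot),N(\cdot))$ is stable. They deduce that at almost every point *some* tangent is Euclidean.

*Non-quadratic energy.* Rectifiability of CD(K,N) spaces is one of the main open problems of the theory [MMR, MR]. Magnabosco–Rossi [MR], building on [MMR], prove it when tangents are assumed to be unique almost everywhere and the measure has positive lower and finite upper $n$-density. Li [L] proves it for MCP(K,N) spaces with finite upper $N$-density, which is a non-collapsing assumption. Ohta [O2] proves a diffeomorphic splitting theorem for smooth Finsler manifolds. Han–Liu [HL], addressing a question of Ambrosio, construct stable essentially non-branching classes that contain nearly Euclidean Minkowski spaces.

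*Shortening.* The Monge–Mather shortening principle [V, Ch. 8] says that two optimal trajectories which are close at an interior time are close at all times. Its classical proof uses the regularity of the geodesic flow, which a lower Ricci bound does not control. On RCD spaces, Deng's theorem and compactness give a non-explicit modulus of non-branching (see [HL, §1]).

### 1.2 Results

Throughout, $(X,\mathsf d)$ is complete and separable, and $\mathfrak m$ has full support and is finite on bounded sets. Geodesics are minimizing and have constant speed. We write $|df|$ for the minimal weak upper gradient and $\mathrm{Ch}(f)=\int|df|^2\,d\mathfrak m$. Let $K\le0$, $1<N<\infty$ and $1\le\Lambda<\infty$.

**Definition.** A ball is *$(K,N,\Lambda)$-admissible* if the following two conditions hold.

1. Any two absolutely continuous probability measures supported in the ball are joined by a Wasserstein geodesic of $X$ that satisfies the CD(K,N) inequalities of [S].
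2. All $f,g\in W^{1,2}(X)$ supported in the ball satisfy
$$2\Lambda^{-1}\mathrm{Ch}(g)\le \mathrm{Ch}(f+g)+\mathrm{Ch}(f-g)-2\,\mathrm{Ch}(f)\le 2\Lambda\,\mathrm{Ch}(g).\tag{P}$$

For $\Lambda=1$, (P) is infinitesimal Hilbertianity, so every point of an $\mathsf{RCD}_{loc}$ set is the centre of an admissible ball. A reversible Finsler manifold $(M,F)$ satisfies (P) if its fundamental tensor satisfies
$$\Lambda^{-1}F(w)^2\le g_v(w,w)\le\Lambda F(w)^2\qquad(v\ne0).\tag{1.1}$$
On a compact manifold this always holds for some $\Lambda$. We never assume that $\Lambda$ is close to $1$.

For Lipschitz curves $\gamma^0,\gamma^1:[0,1]\to X$, define the *defect*
$$\kappa=\frac12\sum_{i=0}^1\int_0^1|\dot\gamma^i_t|^2\,dt-\frac12\min_{\sigma}\sum_{i=0}^1\mathsf d^2\big(\gamma^i_0,\gamma^{\sigma(i)}_1\big)\ \ge0,$$
where $\sigma$ ranges over the two permutations of $\{0,1\}$. The defect vanishes for any two geodesics in the support of an optimal dynamical plan. It also vanishes for any two geodesics with the same initial point.

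**Theorem A (shortening).** *Let $B_{100}(o)$ be $(K,N,\Lambda)$-admissible. There is $C=C(K,N,\Lambda)$ such that, for all Lipschitz curves $\gamma^0,\gamma^1:[0,1]\to B_1(o)$, all $0<\varepsilon\le\frac14$ and all $s,t\in[\varepsilon,1-\varepsilon]$,*
$$\mathsf d(\gamma^0_s,\gamma^1_s)\le\varepsilon^{-C}\big(\mathsf d(\gamma^0_t,\gamma^1_t)+\sqrt\kappa\,\big).\tag{1.2}$$
*Moreover, for every geodesic $\gamma:[0,1]\to B_1(o)$ and $0<r\le\frac12$,*
$$\mathfrak m(B_r(\gamma_s))\le\varepsilon^{-C}\,\mathfrak m(B_r(\gamma_t)).\tag{1.3}$$

There is no exceptional set of geodesics. In particular, geodesics do not branch, and optimal maps between interior times are bi-Lipschitz. Corollary 5.1 derives a reverse Abresch–Gromoll inequality. To our knowledge, (1.2) is new even for smooth Riemannian manifolds. Estimate (1.3) is known for RCD spaces [CN, D].

**Theorem B (structure).** *Let $\Omega\subset X$ be open and connected. Suppose that every point of $\Omega$ is the centre of an admissible ball, with constants that may depend on the point. Then there is an integer $n$ with the following properties.*

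1. *Up to an $\mathfrak m$-null set, $\Omega$ is a countable union of Borel sets, each bi-Lipschitz to a subset of $\mathbb R^n$. Moreover $\mathfrak m|_\Omega\ll\mathcal H^n$.*
2. *At $\mathfrak m$-almost every $x\in\Omega$, the pointed measured Gromov–Hausdorff tangent is unique. It is a normed space $(\mathbb R^n,\|\cdot\|_x)$ with a multiple of Lebesgue measure. The norm is Euclidean where $\Lambda=1$.*

No density, non-collapsing or uniqueness assumption is made. For $\Lambda>1$ the theorem is new even under a global curvature bound. For $\Lambda=1$ it extends the theorems of Mondino–Naber and Bruè–Semola to $\mathsf{RCD}_{loc}$ sets.

**Theorem C (splitting).** *Let $X$ be a CD(0,N) space that satisfies (P) for all $f,g\in W^{1,2}(X)$ and contains a line. Then there are a closed set $Y\subset X$, a measure $\nu$ on $Y$, and a $C(N,\Lambda)$-bi-Lipschitz homeomorphism $\Theta:\mathbb R\times Y\to X$ such that every $\Theta(\cdot,y)$ is a line and $\Theta_\#(\mathcal L^1\otimes\nu)=\mathfrak m$.*

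Normed spaces show that the splitting need not be isometric.

**Corollary D.** *For fixed $K,N,\Lambda$, the class of CD(K,N) spaces satisfying (P) is closed under pointed measured Gromov–Hausdorff convergence. In particular, Theorems A and B, and Theorem C when $K=0$, apply to all limits of complete reversible Finsler manifolds satisfying $\mathrm{Ric}_N\ge K$ and (1.1), collapsed or not.*

Some hypothesis beyond CD(K,N) is needed. Theorem A fails in $(\mathbb R^2,\ell^\infty)$, and the dimension of a CD(0,N) space need not be constant [M]. We do not settle whether CD(K,N) spaces that violate (P) are rectifiable.

### 1.3 Method

We add to a Kantorovich potential a small well around each of the two curves and evolve the two resulting functions by the Hopf–Lax semigroup. Laplacian bounds show that the volume of each well, and the volume of their union, are almost conserved. Initially disjoint wells therefore stay almost disjoint. On the other hand, the weak Harnack inequality shows that each well fills most of a ball around its curve. So the curves cannot approach each other.

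Several ingredients have antecedents. Propagation of Laplacian bounds under the Hopf–Lax semigroup was proved for RCD spaces, using the heat flow, by Mondino–Semola and Gigli–Mondino–Semola [MS, GMSe]. We derive it from entropy convexity. Mean value estimates for excess functions come from [CN]. Counting the mass of merging families of geodesics appears in [RS, D], and transporting dimension along flows appears in [CN, BS].

## 2. Preliminaries

In Sections 2–6, $B_{100}(o)$ is admissible, $B_\rho=B_\rho(o)$, and $C$ denotes constants depending only on $K,N,\Lambda$. Integrals are taken with respect to $\mathfrak m$ unless indicated otherwise. We write $\langle f\rangle_E$ for the mean of $f$ on $E$, and $\mathsf d_z=\mathsf d(z,\cdot)$.

### 2.1 Quoted facts

**(F1)** The ball $\bar B_{20}$ is compact, and any two points of $B_{10}$ are joined by a geodesic. For balls with $\bar B_{2r}(x)\subset B_{30}$, the measure is doubling and
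$$\big\langle|f-\langle f\rangle_{B_r(x)}|^p\big\rangle_{B_r(x)}\le Cr^p\langle|df|^p\rangle_{B_{2r}(x)},\qquad p=1,2.$$
See [S, R], and [ANRV, §§3–4] for the local versions. These inequalities imply a Sobolev inequality on the balls $B_r(x)$ with $x\in B_1$ and $r\le1$ [HK].

**(F2)** Any two measures of finite entropy supported in $B_{10}$ are joined by a Wasserstein geodesic along which $\mathrm{Ent}(\rho\mathfrak m)=\int\rho\log\rho$ is $K$-convex [S].

**(F3)** Let $z\in B_1$ and let $A\subset B_6$ be compact. Let $A_t$ be the set of points $\gamma_t$, where $\gamma$ is a geodesic with $\gamma_0\in A$ and $\gamma_1=z$. Then
$$\mathfrak m(A_t)\ge(1-Ct)\,\mathfrak m(A).$$
This is the Brunn–Minkowski inequality [S, Prop. 2.1] with one set shrunk to $z$.

**(F4)** We use Cheeger's differential calculus [C], which is local and requires only (F1). Almost all of $B_{10}$ is covered by countably many charts $(U,\pi)$, with $U$ Borel and $\pi:X\to\mathbb R^{n}$ Lipschitz, where $n$ may depend on the chart. For every Lipschitz $f$ and almost every $x\in U$ there is a unique $Df(x)$ such that
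$$f(y)=f(x)+Df(x)\cdot(\pi(y)-\pi(x))+o(\mathsf d(x,y)).$$
The corresponding covector is $df(x)\in T^*_xX$. The norm on $T_x^*X$ is $|p|=\mathrm{lip}(p\cdot\pi)(x)$, and $T_xX$ carries the dual norm. After subdividing the charts, these norms are uniformly comparable to the Euclidean norm on each chart.

For Lipschitz $f$, the norm of $df$ equals the minimal weak upper gradient almost everywhere. It is therefore almost everywhere at most the descending slope of $f$, which is an upper gradient. Locally, $W^{1,2}$ is reflexive and Lipschitz functions are dense in it. The differential extends to $W^{1,2}$ and obeys the usual locality, chain and Leibniz rules.

**(F5)** Let $f\not\equiv+\infty$ be lower semicontinuous, bounded below, and equal to $+\infty$ outside $\bar B_5$. Then $F_t(y)=\min_x\{f(x)+\mathsf d^2(x,y)/2t\}$ is locally Lipschitz on $(0,\infty)\times X$, and
$$\partial_tF_t+\tfrac12|dF_t|^2=0\quad\text{a.e. on }(0,\infty)\times B_5 .$$
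See [AGS, §3]. The proof there needs only geodesics from $y$ to the minimizers.

**(F6)** Let $\mathcal D$ be a countable dense subset of $B_{1/10}$. For almost every $x\in B_{1/10}$, every $\xi\in T_xX$ satisfies $|\xi|=\sup_{z\in\mathcal D}|d\mathsf d_z(\xi)|$ [CKS, Thm. 1.6]. For every chart, $\pi_\#(\mathfrak m|_U)\ll\mathcal L^n$ [DMR].

### 2.2 Gradients and Laplacians

Put $H(p)=\frac12|p|^2$ on $T_x^*X$.

**Lemma 2.1.** *For almost every $x\in B_{10}$, the function $H$ is $C^1$, and its derivative $H':T_x^*X\to T_xX$ satisfies*
$$(p-q)\big(H'(p)-H'(q)\big)\ge\Lambda^{-1}|p-q|^2,\qquad |H'(p)-H'(q)|\le\Lambda|p-q|.\tag{2.1}$$

*Proof.* Let $f,g,\chi$ be Lipschitz with compact support in $B_{10}$. Put $g_\delta=\chi\cdot\mathrm{dist}(g,\delta\mathbb Z)$, so that $dg_\delta=\pm\chi\,dg+O(\delta)$ almost everywhere. The expression $E(p,q)=H(p+q)+H(p-q)-2H(p)$ is even in $q$. Applying (P) to $f,g_\delta$ and letting $\delta\to0$ gives
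$$\Lambda^{-1}\int\chi^2|dg|^2\le\int E(df,\chi\,dg)\le\Lambda\int\chi^2|dg|^2 .$$
Let $\chi$ approximate indicator functions, and let $f,g$ run over cut-offs of rational linear combinations of chart components. We obtain $\Lambda^{-1}|q|^2\le E(p,q)\le\Lambda|q|^2$ for all $p,q$, at almost every point.

The Hessian $S$ of any mollification of $H$ thus satisfies $\Lambda^{-1}|q|^2\le S(q,q)\le\Lambda|q|^2$. By Cauchy–Schwarz, $|S(q,q')|\le\Lambda|q||q'|$. Integrating along segments and removing the mollification proves the lemma. ∎

Define $\nabla f=H'(df)$. This operator is not additive, but $\nabla(\lambda f)=\lambda\nabla f$ for all $\lambda\in\mathbb R$.

For an $L^2$ vector field $w$, we write $\operatorname{div}w\le k$ on an open set $V$ if
$$-\int d\phi(w)\le k\int\phi$$
for all nonnegative Lipschitz $\phi$ with compact support in $V$. By density, Sobolev test functions are then allowed too. We write $\Delta f\le k$ for $\operatorname{div}\nabla f\le k$. Lower bounds are defined symmetrically.

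The next two lemmas are variants of results in [G1]. We include local proofs.

**Lemma 2.2.** *Let $f,\varphi$ be Lipschitz. For almost every $x\in B_{10}$ the following holds. If $t_j\downarrow0$, $\ell\ge|d\varphi|(x)$, and*
$$\mathsf d(x,x_j)\le t_j\ell+o(t_j),\qquad\varphi(x_j)-\varphi(x)\ge t_j\ell^2+o(t_j),$$
*then $(f(x_j)-f(x))/t_j\to df(\nabla\varphi)(x)$.*

*Proof.* Let $f$ and $\varphi$ be differentiable at $x$. Any limit point $\xi$ of $(\pi(x_j)-\pi(x))/t_j$ satisfies $|\xi|\le\ell$, and hence
$$d\varphi(\xi)\ge\ell^2\ge\tfrac12|d\varphi|^2+\tfrac12|\xi|^2.$$
This is the equality case of Young's inequality, so $\xi=H'(d\varphi)$. ∎

**Lemma 2.3.** *(a) For $z\in B_1$ we have $\Delta(\mathsf d_z^2/2)\le C$ on $B_6$.*

*(b) If $f_1,f_2$ are Lipschitz and $\Delta f_i\le k$ on an open set $V\subset B_6$, then $\Delta\min(f_1,f_2)\le k$ on $V$.*

*Proof.* (a) Let $\phi\ge0$ be a test function. Put
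$$\phi_t(x)=\sup\{\phi(\gamma_0):\gamma\text{ a geodesic},\ \gamma_t=x,\ \gamma_1=z\},$$
with $\sup\emptyset=0$. Applying (F3) to the superlevel sets of $\phi$ gives $\int\phi_t\ge(1-Ct)\int\phi$.

For small $t$, the quotient $(\phi_t-\phi)/t$ is at most $7\operatorname{Lip}\phi$ and vanishes outside $B_6$. We claim that its upper limit as $t\to0$ is at most $d\phi(\nabla(\mathsf d_z^2/2))$ almost everywhere. Along times with $\phi_t(x)>0$, this is Lemma 2.2 with $\ell=\mathsf d_z(x)$. Along times with $\phi_t(x)=0$, the quotient tends to $-\infty$ if $\phi(x)>0$, while $d\phi=0$ almost everywhere on $\{\phi=0\}$. Fatou's lemma now gives (a).

(b) Put $\vartheta=\min\{1,(f_2-f_1)_+/\delta\}$. Test the two inequalities with $\phi\vartheta$ and $\phi(1-\vartheta)$ respectively, and add:
$$-\int d\phi\big(\vartheta\nabla f_1+(1-\vartheta)\nabla f_2\big)+\int\phi\,d\vartheta(\nabla f_2-\nabla f_1)\le k\int\phi .$$
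The second integral is nonnegative by (2.1). Let $\delta\to0$. ∎

## 3. The Hopf–Lax semigroup preserves Laplacian bounds

We begin with a version of the standard "above the tangent" inequality (compare [G1] and [V, Ch. 23]).

**Lemma 3.1.** *Let $\mu=\rho\mathfrak m$ and $\nu$ be probability measures supported in $\bar B_4$, with $\rho$ Lipschitz and $\mathrm{Ent}(\nu)<\infty$. Let $\varphi$ be Lipschitz on $B_5$. Suppose that every optimal plan from $\mu$ to $\nu$ is concentrated on pairs $(x,y)$ such that $x$ minimizes $\varphi+\frac12\mathsf d_y^2$ on $B_5$. Then*
$$\int d\rho(\nabla\varphi)\le\mathrm{Ent}(\nu)-\mathrm{Ent}(\mu)+\tfrac{|K|}2W_2^2(\mu,\nu).$$

*Proof.* Let $\mathbf P$ be the dynamical plan given by (F2), with marginals $\mu_t$. Let $\gamma$ be $\mathbf P$-typical, of length $\ell$. By the minimality of $\gamma_0$, the descending slope of $\varphi$ at $\gamma_0$ is at most $\ell$, and $\varphi(\gamma_t)-\varphi(\gamma_0)\ge(t-t^2/2)\ell^2$ for small $t$. By (F4) and Lemma 2.2,
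$$\frac{\rho(\gamma_t)-\rho(\gamma_0)}t\to d\rho(\nabla\varphi)(\gamma_0).$$

Fix $\theta>0$. Jensen's inequality gives
$$\mathrm{Ent}(\mu_t)\ge\int\log(\rho+\theta t)\,d\mu_t-\theta t\,\mathfrak m(B_{10}).$$
Hence
$$\frac{\mathrm{Ent}(\mu_t)-\mathrm{Ent}(\mu)}t\ge\int\frac{\log(\rho(\gamma_t)+\theta t)-\log(\rho(\gamma_0)+\theta t)}t\,d\mathbf P-\theta\,\mathfrak m(B_{10}).$$
With $L=8\operatorname{Lip}\rho$, the integrand is bounded in absolute value by $L(1+L/\theta)/\rho(\gamma_0)$, which is $\mathbf P$-integrable. So the integral tends to $\int d\rho(\nabla\varphi)$ as $t\to0$. Use $K$-convexity on the left and let $\theta\to0$. ∎

For bounded measurable $f$, define
$$Q_\tau f(y)=\operatorname*{ess\,inf}_{x\in B_5}\Big\{f(x)+\frac{\mathsf d^2(x,y)}{2\tau}\Big\}.$$
This is the evolution in (F5) of the lower semicontinuous function on $\bar B_5$ given by $f_*(x)=\lim_{r\to0}\operatorname{ess\,inf}_{B_r(x)\cap B_5}f$.

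**Proposition 3.2.** *Let $f\in W^{1,2}(B_6)$ satisfy $0\le f\le M$, and $\Delta f\le k$ on $B_5$. If $2\tau M<1$, then $\Delta Q_\tau f\le k+2|K|M$ on $B_3$.*

*Proof.* Write $Q=Q_\tau$ and $c=\mathsf d^2/2\tau$. Let $\rho$ be a Lipschitz probability density with compact support in $B_3$, and let $\mu=\rho\mathfrak m$. We will move $\mu$ back along the Hopf–Lax minimizers to a measure $\nu$ of controlled entropy.

*Step 1: a penalized dual problem.* For small $\delta>0$, choose a Lipschitz $f_\delta$ with $0\le f_\delta\le M$ and $\|f_\delta-f\|_{W^{1,2}(B_5)}\le\delta^2$. Maximize
$$\int Q\varphi\,d\mu-\frac1{2\delta}\int_{B_5}(\varphi-f_\delta)_+^2$$
over $\varphi\in C(\bar B_5)$. Replacing $\varphi$ by $\max_{y\in\operatorname{supp}\mu}\{Q\varphi(y)-c(\cdot,y)\}$ does not increase $\varphi$ and does not change $Q\varphi$ on $\operatorname{supp}\mu$. So we may restrict to $(9/\tau)$-Lipschitz functions. On these, the functional tends to $-\infty$ as $|\varphi(o)|\to\infty$. By Arzelà–Ascoli there is a $(9/\tau)$-Lipschitz maximizer $\varphi_\delta$.

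Put $\sigma_\delta=\delta^{-1}(\varphi_\delta-f_\delta)_+\mathbf 1_{B_5}$. The first term of the functional is concave and the second is differentiable. Therefore
$$\int Q\zeta\,d\mu-\int\zeta\sigma_\delta\le\int Q\varphi_\delta\,d\mu-\int\varphi_\delta\sigma_\delta\qquad\text{for all }\zeta\in C(\bar B_5).$$
Taking $\zeta=\varphi_\delta\pm1$ shows that $\nu_\delta=\sigma_\delta\mathfrak m$ is a probability measure. The inequality then says that $\varphi_\delta$ solves the Kantorovich dual problem for $(\nu_\delta,\mu)$. Thus
$$Q\varphi_\delta(y)=\varphi_\delta(x)+c(x,y)\tag{3.1}$$
on the support of every optimal plan from $\nu_\delta$ to $\mu$.

*Step 2: the entropy of $\nu_\delta$.* The functions $\varphi_\delta$ are equi-Lipschitz and $\int_{B_5}(\varphi_\delta-M)_+\le\delta$. Hence $\varphi_\delta\le M+o(1)$ on $B_3$ as $\delta\to0$. Also $\varphi_\delta\ge0$ on $\operatorname{supp}\nu_\delta$. So the pairs in (3.1) satisfy
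$$c(x,y)\le\varphi_\delta(y)-\varphi_\delta(x)\le M+o(1).$$
For small $\delta$ this gives $\mathsf d(x,y)<1$. Therefore $\sigma_\delta$ is supported in $B_4$ and is Lipschitz on $X$, and $W_2^2(\nu_\delta,\mu)\le2\tau M+o(1)$.

By (2.1) we have $d\sigma_\delta(\nabla\varphi_\delta-\nabla f_\delta)\ge0$ and $\|\nabla f_\delta-\nabla f\|_{L^2(B_5)}\le\Lambda\delta^2$. Since $\|d\sigma_\delta\|_{L^2}=O(1/\delta)$,
$$\int d\sigma_\delta(\nabla\varphi_\delta)\ge\int d\sigma_\delta(\nabla f)-O(\delta)\ge-k-O(\delta).$$
Lemma 3.1, applied from $\nu_\delta$ to $\mu$ with potential $\tau\varphi_\delta$, yields
$$\mathrm{Ent}(\nu_\delta)\le\mathrm{Ent}(\mu)+\tau(k+|K|M)+o(1).$$

*Step 3: the limit.* Along a subsequence, $\varphi_\delta\to\varphi$ uniformly, $\nu_\delta\to\nu$ weakly, and the optimal plans converge weakly. Then
$$\mathrm{Ent}(\nu)\le\mathrm{Ent}(\mu)+\tau(k+|K|M),\qquad W_2^2(\nu,\mu)\le2\tau M.\tag{3.2}$$
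The identity $Q\varphi(y)=\varphi(x)+c(x,y)$ holds on the support of the limit plan. By duality, it holds on the support of every optimal plan.

Since $\int_{B_5}(\varphi-f)_+=0$, we have $Q\varphi\le Qf$. Moreover, $\nu$ is also the weak limit of $\delta^{-1}(\varphi_\delta-f)_+\mathfrak m|_{B_5}$, so $f_*\le\varphi$ on $\operatorname{supp}\nu$. For $(x,y)$ in the support of the limit plan we get $Qf(y)\le f_*(x)+c(x,y)\le Q\varphi(y)$. Hence $Qf=Q\varphi$ on $\operatorname{supp}\mu$.

Finally, apply Lemma 3.1 from $\mu$ to $\nu$ with potential $-\tau Q\varphi$. By locality and (3.2),
$$-\tau\int d\rho(\nabla Qf)=-\tau\int d\rho(\nabla Q\varphi)\le\tau(k+2|K|M).\qquad∎$$

## 4. Elliptic estimates

Call $(h,w)$ an *elliptic pair* if $h$ is a bounded Sobolev function and $w$ is a vector field with
$$dh(w)\ge\Lambda^{-1}|dh|^2,\qquad|w|\le\Lambda|dh|.$$
By (2.1), $(f_1-f_2,\nabla f_1-\nabla f_2)$ is an elliptic pair whenever $f_1,f_2$ are bounded Sobolev functions. The following estimates are Moser's.

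**Lemma 4.1.** *Let $y\in B_1$, $k\ge0$, and let $(h,w)$ be an elliptic pair.*

*(a) If $r\le\frac12$ and $\operatorname{div}w\ge-k$ on $B_{2r}(y)$, then*
$$\operatorname*{ess\,sup}_{B_r(y)}h\le C\big(\langle h_+^2\rangle_{B_{2r}(y)}^{1/2}+kr^2\big).$$

*(b) Let $r\le\frac18$, let $h\ge0$ be Lipschitz, and let $\operatorname{div}w\le k$ on $B_{8r}(y)$. If $\delta>0$ and $\delta\ge h(y)+kr^2$, then*
$$\langle\log(1+h/\delta)\rangle_{B_{2r}(y)}\le C.$$

*Proof.* (a) By homogeneity, assume that both terms in the bracket are at most $1$. Put $\hat h=\max(h,1)$. For a cut-off $\chi$ and $q\ge2$, testing with $\chi^2(\hat h^{q-1}-1)$ gives
$$\int\chi^2|d\hat h^{q/2}|^2\le Cq^2\int(|d\chi|^2+r^{-2}\chi^2)\,\hat h^q.$$
Moser's iteration with the Sobolev inequality of (F1) gives $\operatorname{ess\,sup}_{B_r(y)}\hat h\le C\langle\hat h^2\rangle^{1/2}_{B_{2r}(y)}\le C$.

(b) The pair $\tilde h=-\log(h+\delta)$, $\tilde w=-w/(h+\delta)$ is elliptic. Testing with $\phi/(h+\delta)$ gives
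$$\int d\phi(\tilde w)+\int\phi\,d\tilde h(\tilde w)\le r^{-2}\int\phi.$$
In particular $\operatorname{div}\tilde w\ge-r^{-2}$. Taking $\phi$ to be the square of a cut-off gives $\langle|d\tilde h|^2\rangle_{B_{4r}(y)}\le Cr^{-2}$.

Apply the Poincaré inequality and part (a) to $\tilde h-\langle\tilde h\rangle_{B_{2r}(y)}$. We get $\tilde h(y)-\langle\tilde h\rangle_{B_{2r}(y)}\le C$. Since $\tilde h(y)\ge-\log(2\delta)$, the claim follows. ∎

Next we construct the wells, by solving an obstacle problem.

**Lemma 4.2.** *Let $u$ be Lipschitz with $\Delta u\le k$ on $B_6$. Let $x\in B_1$, $0<R\le1$, $0<\eta<1$ and $a=\eta R^2$. There is $\psi\in W^{1,2}(B_6)$ with $0\le\psi\le a$ such that*
$$\psi=a\ \text{ a.e. outside }B_R(x),\qquad\psi\le C\sqrt\eta\,a\ \text{ a.e. on }B_{R/4}(x),\qquad\Delta(u+\psi)\le k+1\ \text{ on }B_6.$$

*Proof.* Put $\mathcal R(q)=H(du+q)-H(du)-q(\nabla u)$. By (2.1), $\frac1{2\Lambda}|q|^2\le\mathcal R(q)\le\frac\Lambda2|q|^2$. Let $\psi$ minimize
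$$\int_{B_6}\big(\mathcal R(d\psi)+\psi\big)$$
among Sobolev functions with $0\le\psi\le a$ and $\psi=a$ almost everywhere outside $B_R(x)$. A minimizer exists by convexity and reflexivity. Put $w=\nabla(u+\psi)-\nabla u$.

Truncating a function does not increase $\mathcal R$ of its differential. For a test function $\phi\ge0$, comparison with $\min(\psi+t\phi,a)$ as $t\downarrow0$ therefore gives $\operatorname{div}w\le1$ on $B_6$. This proves $\Delta(u+\psi)\le k+1$. If $\phi$ is supported in $B_R(x)$, comparison with $(\psi-t\phi)_+$ gives $\operatorname{div}w\ge0$ on $B_R(x)$.

Finally, compare with $\min(\psi,a\chi)$, where $\chi=\min\{1,(2\mathsf d_x/R-1)_+\}$. This gives
$$\int_{B_{R/2}(x)}\psi\le\int\mathcal R(a\,d\chi)\le2\Lambda\eta a\,\mathfrak m(B_R(x)).$$
Hence $\langle\psi^2\rangle_{B_{R/2}(x)}\le C\eta a^2$. Lemma 4.1(a), applied to $(\psi,w)$, finishes the proof. ∎

## 5. Proof of Theorem A

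We first treat times $\frac14\le s<t\le\frac34$ with $t-s\le\tau_0$. The constants $\eta\le\frac18$ and $\tau_0<\frac1{200}$ will be chosen in this order, and will depend only on $K,N,\Lambda$.

**Step 1: potentials.** Duality for the $2\times2$ assignment problem gives numbers $\alpha_i,\beta_j$ with
$$\beta_j-\alpha_i\le\tfrac12\mathsf d^2(\gamma^i_0,\gamma^j_1),\qquad\sum_i(\beta_i-\alpha_i)=\tfrac12\min_\sigma\sum_i\mathsf d^2(\gamma^i_0,\gamma_1^{\sigma(i)}).$$
Normalize them so that $\min_i\alpha_i=0$. The two numbers $\frac12\int_0^1|\dot\gamma^i|^2-(\beta_i-\alpha_i)$ are nonnegative and have sum $\kappa$. Define
$$u=\min_i\Big\{\alpha_i+\frac{\mathsf d^2(\gamma^i_0,\cdot)}{2s}\Big\},\qquad v_t=\max_j\Big\{\beta_j-\frac{\mathsf d^2(\cdot,\gamma^j_1)}{2(1-t)}\Big\}.$$
Then $0\le u\le98$ on $B_6$ and $v_t\le2$. By Lemma 2.3, $\Delta u\le C$ and $\Delta v_t\ge-C$ on $B_6$. The triangle and Cauchy–Schwarz inequalities give
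$$v_t(y)\le u(x)+\frac{\mathsf d^2(x,y)}{2(t-s)}\qquad\text{for all }x,y,\tag{5.1}$$
$$u(\gamma^i_s)+\frac{\mathsf d^2(\gamma^i_s,\gamma^i_t)}{2(t-s)}\le v_t(\gamma^i_t)+\kappa.\tag{5.2}$$

**Step 2: wells.** Let $0<R\le\frac23$, $a=\eta R^2$ and $r=\eta R$. Assume that $\kappa\le r^2$. Let $\psi^i$ be given by Lemma 4.2 with centre $\gamma^i_s$. Set
$$U^i_t=Q_{t-s}(u+\psi^i),\qquad g^i_t=(a+v_t-U^i_t)_+ .$$
By (5.1), $U_t^i\ge v_t$, so $0\le g^i_t\le a$. By Proposition 3.2 with $M=100$, there is $k=k(K,N,\Lambda)>0$ such that
$$\Delta U^i_t\le k,\qquad\Delta v_t\ge-k\qquad\text{on }B_3.\tag{5.3}$$

Suppose that $g^i_t(y)>0$. Then
$$u(x)+\psi^i(x)+\frac{\mathsf d^2(x,y)}{2(t-s)}<v_t(y)+a$$
for a set of $x$ of positive measure. For these $x$ we have $\mathsf d^2(x,y)<6(t-s)$, and $\psi^i(x)<a$ by (5.1). Hence
$$g^i_t=0\quad\text{outside }B_{R+\sqrt{6(t-s)}}(\gamma^i_s)\subset B_2.\tag{5.4}$$
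In particular, we can fix $s'\in(s,t)$ so close to $s$ that $g^i_{s'}$ vanishes outside $B_{3R/2}(\gamma^i_s)$ for $i=0,1$.

**Step 3: mass is almost conserved.** Let $U$ be one of $U^0$, $U^1$, $\min(U^0,U^1)$, and put $g=(a+v-U)_+$. Thus $g$ is $g^0$, $g^1$ or $\max(g^0,g^1)$. By (F5), almost everywhere in space and time,
$$\partial_tg=\mathbf 1_{\{g>0\}}\big(H(dU)-H(dv)\big),\qquad dg=\mathbf 1_{\{g>0\}}(dv-dU).$$
Convexity of $H$ gives
$$-dg(\nabla v)\le\partial_tg\le-dg(\nabla U).$$
By (5.4), $g_t$ is a test function on $B_3$. Integrating and using (5.3) and Lemma 2.3(b), we obtain $|\frac d{dt}\int g_t|\le k\int g_t$. Therefore
$$e^{-k\tau_0}\int g_{s'}\le\int g_t\le e^{k\tau_0}\int g_{s'}.\tag{5.5}$$

**Step 4: each well fills a ball.** The pair $(U^i_t-v_t,\nabla U^i_t-\nabla v_t)$ is elliptic, and its vector field has divergence at most $2k$. By (5.2) and Lemma 4.2,
$$(U^i_t-v_t)(\gamma^i_t)\le\kappa+C\sqrt\eta\,a.$$
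Since $\kappa\le r^2=\eta a$, Lemma 4.1(b) applies with $\delta=C\sqrt\eta\,a$. Chebyshev's inequality gives
$$\mathfrak m\big(B_{2r}(\gamma^i_t)\cap\{g^i_t<a/2\}\big)\le\frac{C\,\mathfrak m(B_{2r}(\gamma^i_t))}{\log\big(1+1/(C\sqrt\eta)\big)}.$$
By doubling, we can now fix $\eta$ so small that
$$\mathfrak m\big(B_r(y)\cap\{g^i_t<a/2\}\big)\le\tfrac14\mathfrak m(B_r(y))\qquad\text{whenever }\mathsf d(y,\gamma^i_t)\le r.\tag{5.6}$$

Taking $y=\gamma^i_t$ and using (5.5), we find
$$\tfrac38a\,\mathfrak m(B_r(\gamma^i_t))\le\int g^i_t\le e^ka\,\mathfrak m(B_{3R/2}(\gamma^i_s)).$$
The same argument applies to the time-reversed curves, which have the same defect. By doubling,
$$C^{-1}\mathfrak m(B_R(\gamma^i_s))\le\mathfrak m(B_R(\gamma^i_t))\le C\,\mathfrak m(B_R(\gamma^i_s)),\tag{5.7}$$
where $C$ does not depend on $\tau_0$.

**Step 5: the wells cannot merge.** Suppose that $\gamma^0_s\ne\gamma^1_s$, and take $R=\frac13\mathsf d(\gamma^0_s,\gamma^1_s)$. Assume for contradiction that both $\kappa\le r^2$ and $\mathsf d(\gamma^0_t,\gamma^1_t)\le r$.

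The functions $g^0_{s'}$ and $g^1_{s'}$ are never positive at the same point, so their maximum equals their sum. Use the identity $\min(g^0,g^1)=g^0+g^1-\max(g^0,g^1)$, followed by (5.5), (5.7) and doubling:
$$\int\min(g^0_t,g^1_t)\le(e^{k\tau_0}-e^{-k\tau_0})\int(g^0_{s'}+g^1_{s'})\le C\tau_0\,a\,\mathfrak m(B_r(\gamma^0_t)).$$
By (5.6), however, both $g^0_t$ and $g^1_t$ are at least $a/2$ on a common subset of $B_r(\gamma^0_t)$ with at least half its measure. So the left side is at least $\frac a4\mathfrak m(B_r(\gamma^0_t))$. Fix $\tau_0$ with $C\tau_0<\frac14$ to get a contradiction. Consequently
$$\mathsf d(\gamma^0_s,\gamma^1_s)\le3\eta^{-1}\big(\mathsf d(\gamma^0_t,\gamma^1_t)+\sqrt\kappa\,\big).\tag{5.8}$$
By time reversal, (5.8) also holds with $s$ and $t$ exchanged.

**Step 6: iteration.** Chaining (5.8) a bounded number of times gives (1.2), with a constant $C$ in place of $\varepsilon^{-C}$, for all $s,t\in[\frac14,\frac34]$. Chaining (5.7) with $\gamma^0=\gamma^1=\gamma$ does the same for (1.3).

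Restrict the two curves to an interval $J\subset[0,1]$ and reparametrize by $[0,1]$. The new defect is at most $|J|\kappa$. To see this, replace the curves on $J$ by optimally matched geodesics. The resulting pair still joins the original endpoints, so its action is lower by at most $\kappa$.

Now apply the estimates just proved on the intervals $[0,2^{-j}]$ and $[1-2^{-j},1]$, $j\ge0$. Their middle halves form an overlapping chain, and $O(\log(1/\varepsilon))$ of them cover $[\varepsilon,1-\varepsilon]$. This proves (1.2) and (1.3). ∎

**Corollary 5.1.** *(a) There is $\alpha=\alpha(K,N,\Lambda)>0$ such that any two geodesics in $B_1$ with $\kappa=0$ satisfy*
$$\sup_{0\le s\le1}\mathsf d(\gamma^0_s,\gamma^1_s)\le C\,\mathsf d(\gamma^0_{1/2},\gamma^1_{1/2})^\alpha .$$

*(b) (Reverse Abresch–Gromoll inequality.) Let $\gamma:[0,1]\to B_{1/10}$ be a geodesic of length $\ell$, and put $p=\gamma_{1/4}$, $q=\gamma_{3/4}$. For $x\in B_{1/10}$, let $e=\mathsf d(p,x)+\mathsf d(x,q)-\mathsf d(p,q)$. Then*
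$$\operatorname{dist}(x,\gamma)^2\le C\,e\,(\ell+e).$$

*Proof.* (a) The supremum is at most $\varepsilon^{-C}\mathsf d(\gamma^0_{1/2},\gamma^1_{1/2})+4\varepsilon$. Optimize in $\varepsilon$.

(b) Let $\gamma^0=\gamma$. Let $\gamma^1$ agree with $\gamma$ outside $[\frac14,\frac34]$, and on this interval let it follow a broken geodesic $p\to x\to q$ at constant speed. Then $\kappa=e(\ell+e)$. Apply (1.2) with $t=\varepsilon=\frac14$. ∎

## 6. Proof of Theorem B

After rescaling, it suffices to prove the conclusions on $B=B_{1/10}$ when $B_{100}(o)$ is admissible. The dimension is then locally constant, hence constant on $\Omega$. If $B$ is a single point, take $n=0$. Otherwise $B$ has no isolated points, and by doubling $\mathfrak m$ has no atoms in $B$.

In this section, $L$ denotes constants that may depend on the charts, flow boxes and base point under consideration. They never depend on the parameters $r$ and $\theta$ below.

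**Step 1: flow boxes.** Fix $z\in B$ and rational numbers $0<2\delta<\ell\le\frac12$. Put $I=[\delta,\ell-\delta]$. Let $\Gamma$ be the compact set of unit speed geodesics $\gamma:[0,\ell]\to X$ with $\gamma(0)=z$. Set
$$G=\{\gamma(t):\gamma\in\Gamma,\ t\in I\},\qquad Y=\{\gamma(\ell/2):\gamma\in\Gamma\}.$$
We call $G$ a *flow box*. Any two elements of $\Gamma$ have defect zero, and $|t-t'|\le\mathsf d(\gamma(t),\gamma'(t'))$. By (1.2), the map
$$\Theta:I\times Y\to G,\qquad\Theta(t,\gamma(\ell/2))=\gamma(t),$$
is well defined and bi-Lipschitz. Write its inverse as $(\mathsf d_z,P)$.

Define $\Phi_h(\Theta(t,y))=\Theta(t+h,y)$ whenever $t+h\in I$. These maps are uniformly bi-Lipschitz. Let $\lambda_h$ be the image under $\Phi_h$ of $\mathfrak m$ restricted to the domain of $\Phi_h$. For small $\rho$, doubling and (1.3) give
$$\lambda_h(B_\rho(\Phi_hx))\le\mathfrak m(B_{L\rho}(x))\le L\,\mathfrak m(B_\rho(\Phi_hx)).$$
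By the $5r$-covering lemma and doubling,
$$\lambda_h\le L\,\mathfrak m.\tag{6.1}$$

Apply (F3) to $A=\bar B_{1/4}(z)$. We have $A_t\subset A$ and $\mathfrak m(A_t)\to\mathfrak m(A)$ as $t\to0$. Hence:
$$\text{for each }z\in B,\text{ almost every }x\in B\text{ is an interior point of a geodesic starting at }z.\tag{6.2}$$
Such a point $x$ lies in a flow box for which $\mathsf d_z(x)$ is interior to $I$.

**Step 2: invariant functions.** Let $(y_j)$ be dense in $Y$. Extend the functions $\mathsf d(P(\cdot),y_j)$ from $G$ to nonnegative, uniformly Lipschitz functions $h_j$ on $X$. On $G$ they are invariant under the flow. Lemma 2.2, applied with $\varphi=\mathsf d_z$ along the flow lines, gives
$$d\mathsf d_z(\nabla\mathsf d_z)=1,\qquad dh_j(\nabla\mathsf d_z)=0\qquad\text{a.e. on }G\cap\{\mathsf d_z<\ell-\delta\}.\tag{6.3}$$

We claim that $d\mathsf d_z$ and the $dh_j$ span $T^*_xX$ for almost every $x\in G$. Let $f$ be Lipschitz. For a sufficiently large constant $L_f$, we have on $G$
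$$f=\inf_{j,\ t\in I\cap\mathbb Q}\big\{f(\Theta(t,y_j))+L_f|\mathsf d_z-t|+L_fh_j\big\}.$$
The minima of finitely many of these functions are uniformly Lipschitz, and their differentials lie in the span. By reflexivity and Mazur's lemma, the same holds for the infimum. By locality it holds for $f$ on $G$. Taking $f$ to be the chart components proves the claim.

**Step 3: adapted coordinates.** At almost every $x\in B$, the vectors $\nabla\mathsf d_z(x)$, $z\in\mathcal D$, span $T_xX$. Indeed, let $\xi$ be a unit vector. By (F6), some limit $p$ of covectors $\pm d\mathsf d_z$ satisfies $|p|\le1$ and $p(\xi)=1$. Then $\xi=H'(p)$, so $\xi$ is a limit of vectors $\pm\nabla\mathsf d_z$.

Only countably many charts, flow boxes with $z\in\mathcal D$, and functions $h_j$ are involved. Fix $x_0\in B$ outside all the associated null sets, in a chart $(U,\pi)$ of dimension $n$. We require in particular that $x_0$ is a density point of $U$ and of each of these flow boxes that contains it, and a Lebesgue point of all $D\mathsf d_z$ and $Dh_j$. Here and below, $Df$ is set to zero outside $U$ and wherever it is undefined.

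Choose $z_1,\dots,z_n\in\mathcal D$ such that the vectors $\nabla\mathsf d_{z_i}(x_0)$ form a basis. After an affine change of $\pi$, we have $\pi(x_0)=0$ and $d\pi(\nabla\mathsf d_{z_i})(x_0)=e_i$. Choose a flow box $G_i\ni x_0$ for $z_i$, with $\mathsf d_{z_i}(x_0)$ interior to its time interval. Denote its flow by $\Phi^i$.

By Step 2, we can complete $\mathsf d_{z_i}$ by $n-1$ invariant functions to a map $\zeta:X\to\mathbb R^n$ with $D\zeta(x_0)$ invertible. By (6.3), $D\zeta(x_0)e_i=(1,0,\dots,0)$. The Lipschitz map $\xi^i=D\zeta(x_0)^{-1}(\zeta-\zeta(x_0))$ therefore satisfies
$$\xi^i(\Phi^i_hx)=\xi^i(x)+he_i,\qquad\xi^i=\pi+o(\mathsf d_{x_0}),\qquad\lim_{r\to0}\langle\omega_i\rangle_{B_r(x_0)}=0.\tag{6.4}$$
Here $\omega_i=\min\{1,\|D\xi^i-\mathrm{Id}\|\}$ at the points of $U\cap G_i$ where $\xi^i$ is differentiable, and $\omega_i=1$ elsewhere.

**Step 4: the chart does not collapse distances.** We claim that
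$$\liminf_{x\to x_0}\frac{|\pi(x)-\pi(x_0)|}{\mathsf d(x,x_0)}>0.\tag{6.5}$$
The idea is to use the flows to remove the partial derivatives of $\mathsf d_{x_0}$ one at a time, while changing the function only by about $|\pi|$.

Fix $\theta\in(0,1)$. In this step, $o(\cdot)$ refers to $r\to0$ with $\theta$ fixed. Put $A_n=4$, $A_{i-1}=(2+\operatorname{Lip}\xi^i)A_i$ and $V_i=B_{A_ir}(x_0)$. Starting from $f_0=\mathsf d_{x_0}$, we construct $L$-Lipschitz functions $f_1,\dots,f_n$, depending on $r$, such that
$$\Big\langle\sum_{j\le i}|D_jf_i|\Big\rangle_{V_i}=o(1),\tag{6.6}$$
$$|f_i-f_{i-1}|\le L(|\pi|+\theta r)+o(r)\quad\text{on }\bar B_r(x_0).\tag{6.7}$$

Suppose that $f_{i-1}$ has been constructed. Write $\xi=\xi^i$, with components $\xi_1,\dots,\xi_n$. For $t\in[0,\theta r]$ and $x\in G_i\cap V_i$, put
$$T_t(x)=\Phi^i_{t-\xi_i(x)}(x).$$
For small $r$, this map is well defined, $L$-Lipschitz, and takes values in $V_{i-1}$. Let $\Pi$ be the projection of $\mathbb R^n$ that sets the $i$-th coordinate to zero. By (6.4),
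$$\xi\circ T_t=\Pi\xi+te_i.\tag{6.8}$$
Let $f_i$ be a McShane extension of $f_{i-1}\circ T_t$, for a value of $t$ chosen below.

On $G_i\cap V_i$ we have $|f_i-f_{i-1}|\le L(|\xi_i|+\theta r)$. Since $x_0$ is a density point and $\mathfrak m$ is doubling, $G_i$ is $o(r)$-dense in $\bar B_r(x_0)$. Together with (6.4), this proves (6.7).

For (6.6), put $F=\omega_i+\sum_{j<i}|D_jf_{i-1}|$ at the points of $U$ where $f_{i-1}$ is differentiable, and $F=1$ elsewhere. By induction and (6.4), $\langle F\rangle_{V_{i-1}}=o(1)$.

Let $x\in G_i\cap V_i$ be a density point of $G_i$, and put $y=T_t(x)$. Suppose that $\omega_i(x)\le\frac12$ and $F(y)\le\frac12$. Then $f_{i-1}$ is differentiable at $y$ with respect to $\xi$, with coefficients $Df_{i-1}(y)D\xi(y)^{-1}$. A first-order expansion of a Lipschitz function along a set of density one is valid in the whole space. So (6.8) gives
$$Df_i(x)=Df_{i-1}(y)\,D\xi(y)^{-1}\,\Pi\,D\xi(x).$$
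This differs from $Df_{i-1}(y)\Pi$ by at most $L(\omega_i(x)+\omega_i(y))$. Hence
$$\sum_{j\le i}|D_jf_i(x)|\le L\big(\omega_i(x)+F(T_tx)\big).\tag{6.9}$$
If $\omega_i(x)>\frac12$ or $F(y)>\frac12$, then (6.9) holds trivially. Outside $G_i$, its left side is at most $L\omega_i$.

Substitute $h=t-\xi_i(x)$, which satisfies $|h|\le Lr$, and use (6.1):
$$\frac1{\theta r}\int_0^{\theta r}\int_{G_i\cap V_i}F(T_tx)\,d\mathfrak m(x)\,dt\le\frac L\theta\int_{V_{i-1}}F=o(\mathfrak m(V_i)).$$
Choose $t$ for which the inner integral is at most its average. Then (6.9) gives (6.6), and the construction is complete.

For $i=n$, (6.6) and the density of $U$ at $x_0$ give $\langle|df_n|\rangle_{B_{4r}(x_0)}=o(1)$. By the Poincaré inequality, the mean oscillation of $f_n$ on $B_{2r}(x_0)$ is $o(r)$. Since $f_n$ is $L$-Lipschitz and $\mathfrak m$ is doubling, its oscillation on $\bar B_r(x_0)$ is $o(r)$.

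If $\mathsf d(x,x_0)=r$, summing (6.7) at $x$ and at $x_0$ yields
$$r=f_0(x)-f_0(x_0)\le L|\pi(x)|+L\theta r+o(r).$$
Since $L$ does not depend on $\theta$, we may take $L\theta\le\frac12$. This proves (6.5).

**Step 5: rectifiability and tangents.** By (6.5), almost all of $U\cap B$ is covered by the Borel sets
$$\{x_0\in U\cap B:\ \mathsf d(x,x_0)\le j|\pi(x)-\pi(x_0)|\text{ for all }x\in B_{1/j}(x_0)\},\qquad j\in\mathbb N.$$
Split the $j$-th set into countably many Borel pieces $E$ of diameter less than $1/j$. On each piece, $\pi$ is bi-Lipschitz. By (F6), $\pi_\#(\mathfrak m|_E)=\vartheta\mathcal L^n$ for some density $\vartheta$. In particular, $\mathfrak m|_E\ll\mathcal H^n$.

Almost every $x\in E$ is a density point of $E$, and $\pi(x)$ is a Lebesgue point of $\vartheta$ with $0<\vartheta(\pi(x))<\infty$. Kirchheim's metric differentiation theorem [Ki], applied to $(\pi|_E)^{-1}$, gives for almost every such $x$ a norm with
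$$\mathsf d(y,y')=\|\pi(y)-\pi(y')\|_x+o\big(\mathsf d(x,y)+\mathsf d(x,y')\big),\qquad y,y'\in E.$$
The set $E$ is $o(r)$-dense in $B_r(x)$, and $\pi(E)$ is $o(r)$-dense in the Euclidean $r$-ball about $\pi(x)$. So the maps $r^{-1}(\pi-\pi(x))$ realize the convergence
$$(X,r^{-1}\mathsf d,r^{-n}\mathfrak m,x)\longrightarrow\big(\mathbb R^n,\|\cdot\|_x,\vartheta(\pi(x))\mathcal L^n,0\big)\qquad(r\to0).\tag{6.10}$$
It also follows that the dual norm of $\|\cdot\|_x$ is $p\mapsto\mathrm{lip}(p\cdot\pi)(x)$. When $\Lambda=1$, this norm satisfies the parallelogram identity by the proof of Lemma 2.1.

**Step 6: the dimension is constant.** By (6.10), for almost every $x\in B$ the ratio $\mathfrak m(B_r(x))/r^{n(x)}$ has a positive finite limit, where $n(x)$ is the dimension of the chart at $x$.

The set of pairs $(z,x)$ described in (6.2) is $\sigma$-compact. By Fubini's theorem, for almost every $(x,y)\in B\times B$, each of the two points is an interior point of a geodesic starting at the other. Let $w$ be the midpoint of a geodesic from $x$ to $y$. By concatenation, this geodesic extends to a geodesic beyond $y$, and also to one beyond $x$. Two applications of (1.3) show that $\mathfrak m(B_r(x))$, $\mathfrak m(B_r(w))$ and $\mathfrak m(B_r(y))$ are comparable as $r\to0$. Hence $n(x)=n(y)$. ∎

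## 7. Splitting and limits

**Proof of Theorem C.** Every ball in every rescaling of $X$ is $(0,N,\Lambda)$-admissible. So the preceding results hold at all scales, with constants $C(N,\Lambda)$.

Let $\gamma$ be a unit speed line, and let $b^\pm=\lim_{T\to\infty}(\mathsf d_{\gamma(\pm T)}-T)$. The function
$$\Psi_T=\frac{\mathsf d^2_{\gamma(-T)}}{2T}-\Big(T-\frac{\mathsf d^2_{\gamma(T)}}{2T}\Big)$$
is nonnegative, vanishes at $\gamma(0)$, and tends to $b^++b^-$. By Lemmas 2.3(a) and 4.1(b), for every $r>0$,
$$\big\langle\log\big(1+T\Psi_T/(Cr^2)\big)\big\rangle_{B_{2r}(\gamma(0))}\le C.$$
Letting $T\to\infty$ and using Fatou's lemma gives $b^++b^-=0$.

Put $b=b^-$ and $Y=\{b=0\}$. Joining rays asymptotic to the two ends of $\gamma$, we see that every point lies on a unit speed line $\sigma$ with $b(\sigma(t))=t$. Call such a line *calibrated*. Two calibrated lines satisfy $\mathsf d(\sigma(-T),\sigma'(T))\ge2T$, so their restrictions to $[-T,T]$ have defect zero. Applying Theorem A after rescaling, with $T$ large, gives
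$$\mathsf d(\sigma(s),\sigma'(s))\le C\,\mathsf d(\sigma(t),\sigma'(t))\qquad\text{for all }s,t\in\mathbb R.$$
Thus the calibrated line through a point is unique. As in Step 1 of Section 6, $\Theta(t,\sigma(0))=\sigma(t)$ is a $C$-bi-Lipschitz homeomorphism from $\mathbb R\times Y$ onto $X$.

Let $\Phi_h$ be translation by $h>0$ along the calibrated lines, and let $A$ be compact. Apply (F3) with $z=\gamma(T)$ and $t=h/T$. The resulting sets $A_{h/T}$ have measure at least $(1-Ch/T)\mathfrak m(A)$. Any limit $x'$ of points of these sets, as $T\to\infty$, satisfies $\mathsf d(x,x')=h=b(x')-b(x)$ for some $x\in A$. Concatenation gives a calibrated line through $x$ and $x'$, so $x'=\Phi_h(x)$. Hence $\mathfrak m(\Phi_hA)\ge\mathfrak m(A)$.

The same argument with $\gamma(-T)$ applies to $\Phi_{-h}$, so $\Phi_h$ preserves $\mathfrak m$. The measure $\Theta^{-1}_\#\mathfrak m$ is therefore translation invariant, and has the form $\mathcal L^1\otimes\nu$. ∎

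**Proof of Corollary D.** The CD(K,N) condition is stable [S, V]. Along a converging sequence of such spaces, the Cheeger energies Mosco-converge [GMSa, Thm. 6.8]. Thus they are lower semicontinuous along $L^2$-convergent sequences, and every function on the limit has a strongly convergent recovery sequence.

Recovery sequences for $f$ and $g$ pass the upper bound in (P) to the limit. Recovery sequences for $f+g$ and $f-g$ pass the lower bound to the limit.

A complete Finsler manifold with $\mathrm{Ric}_N\ge K$ is CD(K,N) [O1]. By duality, (1.1) gives $\Lambda^{-1}|q|^2\le H''(p)(q,q)\le\Lambda|q|^2$ for $p\neq0$, and this implies (P). ∎
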